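\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[The Density of States at Weak Disorder]{The Band Edge of Gaussian Random Schr\"odinger Operators and a Wegner Estimate Independent of the Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wegner's bound on the density of states of a random Schr\"odinger operator diverges as the disorder tends to zero. We prove that for $-\Delta+\lambda V$ on $\R^d$, $d\geq3$, with a smooth short-range Gaussian potential $V$, the density of states itself stays bounded and converges to the free one, uniformly on every half-line $(-\infty,E]$. No neighborhood of the band edge is excluded. In three dimensions we obtain the square-root law down to the distance $\lambda^{4-\eps}$ from the shifted edge. Dimensions one and two and the limit of high energies are treated as well.
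\end{abstract}

\maketitle

\section{Introduction and Main Results}

Consider the operator $-\Delta$ in $L^2(\R^d)$. Its integrated density of states is
\[
N_0(E)=c_dE_+^{d/2},\qquad c_d=(4\pi)^{-d/2}/\Gamma(1+d/2),
\]
and its density of states $n_0=N_0'$ obeys Euler's relation
\begin{equation}\label{euler}
E\,n_0(E)=\tfrac d2\,N_0(E).
\end{equation}
This is the virial theorem for a free particle. It expresses the derivative of a monotone function through the function itself, and the function is far more stable under perturbations than its derivative.

We will see that \eqref{euler} remains approximately true, at almost every single energy, when a weak Gaussian potential is added. Let $u$ be a real smooth function on $\R^d$ such that, for some $c_0>0$ and all multi-indices $\alpha$,
\begin{equation}\label{u}
|\partial^\alpha u(x)|\leq C_\alpha e^{-c_0|x|},
\end{equation}
and assume $\int u>0$. Let $V$ be the convolution of $u$ with white noise. This is the centered stationary Gaussian field with covariance $\mathcal C(x)=\int u(x+y)u(y)\,dy$. The covariance $e^{-|x|^2}$ is an example. For $0<\lambda\leq1$ the integrated density of states $N_\lambda$ of $-\Delta+\lambda V$ is determined by
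\begin{equation}\label{FK}
\int e^{-tE}dN_\lambda(E)=(4\pi t)^{-d/2}\,\E_\beta\exp\Big(\frac{\lambda^2}2\int_0^t\!\!\int_0^t\mathcal C(\beta_s-\beta_{s'})\,ds\,ds'\Big),
\end{equation}
where $\beta$ is the Brownian loop of duration $t$ generated by $\Delta$. Moreover, $N_\lambda(E)/N_0(E)\to1$ as $E\to\infty$. For both facts see \cite{PF}. The function $N_\lambda$ is locally Lipschitz continuous (see \cite{FHLM} or Lemma \ref{wegner} below), and we write $n_\lambda=N_\lambda'$. Statements about $n_\lambda(E)$ are meant for almost every $E$.

Throughout, $0<\eps<1$ is arbitrary. Constants $C,c>0$ depend on $d$, $u$, $\eps$, and on any exponents that have been fixed. They never depend on $\lambda$, on the energy, or on the volume.

\begin{theorem}\label{Th1}
Let $d\geq1$. For $0<\lambda\leq1$ and $E\geq1$,
\[
\Big|\frac{n_\lambda(E)}{n_0(E)}-1\Big|\leq C\Big(\frac\lambda E\Big)^{1-\eps}.
\]
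\end{theorem}

A constant factor can be absorbed in $u$. Thus, at any fixed strength of the disorder, Weyl's law for $N_\lambda$ may be differentiated.

Near the bottom of the free spectrum the potential is no longer small compared with the kinetic energy, and the band edge moves. We put
\[
E_\lambda=-\lambda^2\sigma,\qquad \sigma=\frac1{(2\pi)^d}\int\frac{|\hat u(p)|^2}{|p|^2}\,dp\qquad\text{if }d\geq3,
\]
where $\hat u(p)=\int e^{-ip\cdot x}u(x)\,dx$, and $E_\lambda=0$ if $d\leq2$. Let $\kappa=4/3$ for $d=1$, $\kappa=2$ for $d=2$, and $\kappa=4$ for $d\geq3$. Our main result is the following.

\begin{theorem}\label{Th2}
Let $0<\lambda\leq1$ and $\delta=\lambda^{\kappa-\eps}$.

(i) If $E_\lambda+\delta\leq E\leq1$, then
\[
\Big|\frac{n_\lambda(E)}{n_0(E-E_\lambda)}-1\Big|\leq C\Big(\frac{\lambda}{(E-E_\lambda)^{1/\kappa}}\Big)^{1-\eps}.
\]

(ii) If $E\leq E_\lambda+\delta$, then $n_\lambda(E)\leq C\lambda^{-1}\delta^{d/4}$.

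(iii) If $E\leq E_\lambda-\delta$, then $n_\lambda(E)\leq C_l\lambda^l$ for every $l$.
\end{theorem}

For $d=3$ this says that $n_\lambda(E)\sim\sqrt{E-E_\lambda}/4\pi^2$ above a window of width $2\lambda^{4-\eps}$ around $E_\lambda$. Inside the window $n_\lambda=O(\lambda^{2-\eps})$, and below it $n_\lambda$ is smaller than any power of $\lambda$. For $d\leq3$ the exponent in (ii) is optimal up to a multiple of $\eps$, as one sees by using (i) with a smaller $\eps$. For $d\geq4$ we do not claim that the window or the bound in it is optimal.

Together the two theorems give a Wegner estimate which is independent of the disorder and has no exceptional energies.

\begin{corollary}\label{Cor}
Let $d\geq3$. For $0<\lambda\leq1$ and $E\in\R$,
\[
|n_\lambda(E)-n_0(E)|\leq C\lambda^{1-\eps}(1+E_+)^{d/2-1}.
\]
In particular, $N_\lambda(E)-N_\lambda(E')\leq C(1+E_+)^{d/2-1}(E-E')$ for all $E'<E$.
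\end{corollary}

For $d=3$ the power of $\lambda$ cannot exceed one, since $n_\lambda$ is of order $\lambda$ near $E_\lambda/2$, where $n_0$ vanishes. For $d=1$ there is no uniform bound. For $d=2$ we fall short of one inside the window, where Theorem \ref{Th2} gives only $O(\lambda^{-\eps})$.

Wegner's estimate \cite{W} for the lattice model has a constant of order $\lambda^{-1}$. Its version for Gaussian potentials on $\R^d$ is due to Fischer, Hupfer, Leschke, and M\"uller \cite{FHLM}, see also \cite{HLMW}. Their bound is of order $\lambda^{-1}$ as $\lambda\to0$ and of order $E^{d/2}$ as $E\to\infty$.

Whether the density of states stays bounded as $\lambda\to0$ in dimension $d\geq2$ is a well-known question. On the lattice, Schenker \cite{S} proved H\"older continuity of the integrated density of states uniformly in $\lambda$, with an exponent smaller than one; see also \cite{HKS}. Black, Drogin, and Hern\'andez \cite{BDH} control the lattice resolvent at distance $\lambda^{2+c}$ from the real axis, which determines the density of states after smoothing on that scale. Pointwise results exist in one dimension \cite{CK}, and Poirot \cite{P} obtained an expansion for a two-dimensional model with an infrared cut-off on the potential. The threshold in part (iii) is the counterpart of the one below which Elgart \cite{E} proved localization on $\Z^3$. We know of no published uniform bound for the operators considered here with $d\geq2$.

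Our proof uses the behavior of white noise under dilations. It therefore does not apply to lattice or alloy-type models. Theorem \ref{Th1} is proved in Section \ref{sec2}, and Theorem \ref{Th2} and Corollary \ref{Cor} are proved in Section \ref{sec3}.

\section{Energies Away from the Band Edge}\label{sec2}

We work on the tori $\T_L=\R^d/L\Z^d$ with real $L\geq1$, and write $|x|$ for the distance from $x$ to the origin. Let $\gamma_j$, $j\in\Z^d$, be the Fourier coefficients of a real white noise on $\T_1$. Then
\[
\xi_L(x)=L^{-d/2}\sum_j\gamma_je^{2\pi ij\cdot x/L}
\]
is a white noise on $\T_L$. From now on
\[
V=u*\xi_L,\qquad W=\tilde u*\xi_L,\qquad \tilde u=\big(1+\tfrac d4\big)u+\tfrac12\,x\cdot\nabla u,
\]
and $H=H_L=-\Delta+\lambda V$ acts in $L^2(\T_L)$. Let $P_I$ be its spectral projection for an interval $I$, and put
\[
N^L(I)=L^{-d}\,\E\tr P_I,\qquad N^L(E)=N^L((-\infty,E]).
\]
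The covariance of $V$ is the periodization of $\mathcal C$. By the Feynman--Kac formula the Laplace transform of $N^L$ therefore converges to \eqref{FK} as $L\to\infty$. Hence $N^L\to N_\lambda$ at all points of continuity, and $N^L(E)\leq Ce^E$.

By \emph{unit cubes} we mean the cells of a partition of $\T_L$ into equal cubes with side in $[\frac12,1]$. For a cube $B$ we let $e_B$ be its indicator function, normalized in $L^2$. The norm $\|\cdot\|_q$ refers to the probability space, and $\|\cdot\|$ to $L^2(\T_L)$.

We start from the spectral averaging inequality, see \cite{CH,St}.

\begin{lemma}\label{SA}
Let $A$ be self-adjoint in $L^2(\T_L)$ and let $\theta>0$ be a continuous function. Then for every interval $I$ and every $f\in L^2(\T_L)$,
\[
\int_\R\langle f,\mathbf 1_I(A+t\theta)f\rangle\,dt\leq|I|\int\frac{|f|^2}\theta .
\]
\end{lemma}

We call a continuous vector-valued random field $X$ on $\T_L$ \emph{polynomial of degree $m$} if it is a translation covariant function of $\xi_L$ and is a polynomial in $t$ of degree at most $m$ along every line $\xi_L+th$, $h\in L^2(\T_L;\R)$.

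\begin{lemma}\label{wegner}
(i) If $B\subset\T_L$ is a cube with side $\ell\geq1/12$, then
\[
\E\langle e_B,P_Ie_B\rangle\leq C\lambda^{-1}\ell^{d/2}|I|.
\]

(ii) Let $X$ be polynomial of degree $m$, let $q,r\geq1$, and put $M(y)=\sup_{|x-y|\leq r}|X(x)|$. If $I\subset(-\infty,E]$ with $E\geq1$, then
\[
L^{-d}\,\E\tr\big[M^qP_I\big]\leq C_{m,q}\,\lambda^{-1}E^{1+d/2}\,\|M(0)\|_{2q}^q\,|I|.
\]
\end{lemma}

\begin{remark}
The choice $X=1$ gives $n_\lambda(E)\leq C\lambda^{-1}(1+E_+)^{1+d/2}$. The proof isolates one Gaussian variable, as in \cite{FHLM}. We will apply part (ii) to weights whose moments are so small that the factor $\lambda^{-1}$ does no harm.
\end{remark}

\begin{proof}
For $R\geq1$ let $h$ be the function $e^{-|x|/R}$, normalized in $L^2(\T_L)$, and let $\theta=u*h$. We have $|h(x-y)-h(x)|\leq(e^{|y|/R}-1)h(x)$. By \eqref{u} and $\int u>0$, there is $R_0\geq1$ such that for $R\geq R_0$
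\begin{equation}\label{theta}
cR^{-d/2}e^{-|x|/R}\leq\theta(x)\leq C.
\end{equation}
Write $\xi_L=\xi'+th$ with $t=\langle h,\xi_L\rangle$. Then $t$ is standard normal and independent of $\xi'$, and $V=V'+t\theta$ with $V'=u*\xi'$.

To prove (i), center $B$ at the origin, take $R=R_0+\ell$, and apply Lemma \ref{SA} to the function $\lambda\theta$ with $\xi'$ fixed.

For (ii) take $R=R_0$ and $\chi(x)=e^{-|x|}$. Fix $\xi'$ and $i\in\Z$, and let $t\in[i,i+1]$. For a unit cube $Q$ put
\[
A_Q=E+2+\sup_Q|V'|+(|i|+1)\sup\theta .
\]
Divide $Q$ into at most $CA_Q^{d/2}$ equal cubes $B$ with side at most $A_Q^{-1/2}$. Let $H\psi=\mu\psi$ with $\psi$ real and $\mu\leq E$, and put $f=\chi\psi$. Since $|\nabla\chi|\leq\chi$,
\[
\|\nabla f\|^2=\int(\mu-\lambda V)f^2+\|\psi\nabla\chi\|^2\leq\sum_Q(A_Q-1)\int_Qf^2 .
\]
The Poincar\'e inequality on $B\subset Q$ gives $A_Q\int_Bf^2\leq\int_B|\nabla f|^2+A_Q\langle e_B,f\rangle^2$. Summing over all $B$ and comparing, we find
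\[
\|\chi\psi\|^2\leq\sum_QA_Q\sum_{B\subset Q}\langle\chi e_B,\psi\rangle^2 .
\]
We sum over an eigenbasis of $P_I$ and use Lemma \ref{SA} and \eqref{theta}. This yields
\begin{equation}\label{local}
\int_i^{i+1}\tr[\chi P_I\chi]\,dt\leq C\lambda^{-1}|I|\sum_QA_Q^{1+d/2}\sup_Q\chi .
\end{equation}

Let $M_1=\sup_{|y|\leq1}M(y)$. By stationarity the left side of (ii) is at most $C\,\E\big[M_1^q\tr[\chi P_I\chi]\big]$. A covering of the ball of radius $r+1$ by balls of radius $r$ shows that $\|M_1\|_{2q}\leq C\|M(0)\|_{2q}$. For fixed $\xi'$, the variable $M_1$ is the norm of a polynomial in $t$ of degree at most $m$. Consequently
\[
M_1\leq C(1+|t|)^m\,\E[M_1\mid\xi'].
\]
All moments of $\sup_Q|V'|$ are bounded uniformly in $Q$ and $L$. We now sum \eqref{local} over $i$ against the Gaussian density of $t$ and apply the Cauchy--Schwarz and Jensen inequalities in $\xi'$. This gives (ii).
\end{proof}

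The next lemma is the substitute for \eqref{euler}.

\begin{lemma}\label{virial}
Let $J$ be a bounded open interval, $a\in\R$, and $\alpha,\beta\geq0$. Suppose that for all sufficiently large $L$ and all intervals $I\subset J$
\begin{equation}\label{hyp}
L^{-d}\big|\E\tr[(\lambda W-a)P_I]\big|\leq\alpha N^L(I)+\beta|I| .
\end{equation}
Then for $E\in J$
\[
\big|(E-a)\,n_\lambda(E)-\tfrac d2N_\lambda(E)\big|\leq\alpha\,n_\lambda(E)+\beta .
\]
\end{lemma}

\begin{proof}
After rescaling to $\T_1$, the operator $H_L$ becomes
\[
-L^{-2}\Delta+\lambda L^{-d/2}\sum_j\hat u(2\pi j/L)\,\gamma_je^{2\pi ij\cdot x}.
\]
Almost surely this is a smooth family with fixed domain and compact resolvent. The function $-(\frac d2+p\cdot\nabla)\hat u$ is the Fourier transform of $(\frac d2+x\cdot\nabla)u=2(\tilde u-u)$. Therefore
\[
L\,\partial_LH_L=-2(H_L-\lambda V)+2\lambda(W-V)=-2(H_L-\lambda W).
\]
Let $0\leq g\in C_c^\infty(J)$ and $f(E)=\int_E^\infty g$. The Feynman--Hellmann formula, whose integrated form is the Birman--Solomyak formula for the spectral shift function \cite{BS}, gives
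\[
L\,\partial_L\tr f(H_L)=2\tr\big[g(H_L)(H_L-\lambda W)\big].
\]
Locally uniformly in $L$, both traces are bounded by polynomials in $\sup|V|$ and $\sup|W|$. We may thus take expectations. For
\[
\Phi(L)=L^{-d}\,\E\tr f(H_L)=\int g(E)N^L(E)\,dE
\]
we obtain
\[
L\Phi'(L)+d\,\Phi(L)-2\int g(E)(E-a)\,dN^L(E)=-2L^{-d}\,\E\tr\big[g(H_L)(\lambda W-a)\big].
\]
By \eqref{hyp} the right side has modulus at most $2\alpha\int g\,dN^L+2\beta\int g$.

Integrate over $L\in[L_0,eL_0]$ with respect to $dL/L$ and let $L_0\to\infty$. The first term contributes $\Phi(eL_0)-\Phi(L_0)$, which tends to zero because $\Phi$ has a limit. What remains is
\[
\Big|\int g(E)\big[(E-a)n_\lambda(E)-\tfrac d2N_\lambda(E)\big]dE\Big|\leq\int g(E)\big[\alpha\,n_\lambda(E)+\beta\big]dE .
\]
Since $g\geq0$ is arbitrary, the lemma follows.
\end{proof}

Lemma \ref{virial} leads to a differential inequality, which we will integrate downwards from high energies. Suppose that on an interval $0<z_0<z<z_1\leq\infty$
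\begin{equation}\label{ode}
\big|z\,n_\lambda(a+z)-\tfrac d2N_\lambda(a+z)\big|\leq\zeta(z)\big(z\,n_\lambda(a+z)+z^{d/2}\big),
\end{equation}
where $\zeta\leq\frac12$ is a multiple of a fixed negative power of $z$. Put $y(z)=z^{-d/2}N_\lambda(a+z)$. From \eqref{ode} we get first $z^{1-d/2}n_\lambda(a+z)\leq d\,y+1$ and then
\[
|z\,y'|\leq\zeta\,(d\,y+2).
\]
Hence $\log(d\,y+2)$ varies by at most $C\zeta(z)$ between $z$ and $z_1$. Also $z^{1-d/2}n_\lambda(a+z)=\frac d2y+zy'$. If $y(z_1)=c_d+O(\zeta(z_1))$, it follows that on $(z_0,z_1)$
\begin{equation}\label{odesol}
y(z)=c_d+O(\zeta(z)),\qquad n_\lambda(a+z)=n_0(z)\big(1+O(\zeta(z))\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{Th1}]
Let $E_0\geq1$, $\rho=\lambda/E_0$, and $q=2/\eps$. Since $x\leq1+x^q$ for $x\geq0$,
\[
\lambda|W|=\rho^{1-\eps}E_0\cdot\rho^\eps|W|\leq\rho^{1-\eps}E_0\big(1+\rho^2|W|^q\big).
\]
By Lemma \ref{wegner} (ii) with $X=W$, condition \eqref{hyp} holds on $J=(E_0,2E_0)$ with $a=0$ and
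\[
\alpha=\rho^{1-\eps}E_0,\qquad \beta=C\rho^{3-\eps}\lambda^{-1}E_0^{2+d/2}\leq C\rho^{1-\eps}E_0^{d/2}.
\]
Lemma \ref{virial} now gives the inequality \eqref{ode} for all $z>1$, with $a=0$ and $\zeta(z)=C(\lambda/z)^{1-\eps}$. We know that $y(\infty)=c_d$. Thus \eqref{odesol} proves the theorem on the half-line where $\zeta\leq\frac12$. If $\zeta(E)>\frac12$, then $\lambda\geq c$ and $E\leq C$, and the claim follows from Lemma \ref{wegner} (ii) with $X=1$.
\end{proof}

For later use we record that \eqref{odesol} also gives
\begin{equation}\label{N1}
N_\lambda(1)=c_d+O(\lambda^{1-\eps})\qquad\text{as }\lambda\to0 .
\end{equation}

\section{Energies Near the Band Edge}\label{sec3}

A pointwise bound on $\lambda W$ is of no use for energies below $\lambda$. We will show instead that $\langle\psi,\lambda W\psi\rangle$ is very close to $E_\lambda$ for most eigenfunctions $\psi$ near the edge. In this section
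\[
\delta^{1/2}\leq k\leq1,\qquad \rho=\lambda k^{-2/\kappa},\qquad \eta=\rho^{1-\eps},\qquad \Lambda=\log(2/k),
\]
and $L\geq1/k$ is sufficiently large depending on $k$. Since $\rho\leq\lambda^{\eps/\kappa}$ and $k\geq\lambda^2$, we have
\begin{equation}\label{poly}
\max(\lambda^{-1},k^{-1})\leq\rho^{-8/\eps}.
\end{equation}
If $\lambda$ is bounded away from zero, Theorem \ref{Th2} follows from Lemma \ref{wegner} (ii) with $X=1$. We therefore assume that $\lambda$ is small, and in particular that $\eta\leq\frac14$.

For smooth real functions $w$ and $\dot w$ on $\T_L$ we put $D=\nabla-\nabla w$ and
\[
U=\lambda V-\Delta w-|\nabla w|^2,\qquad \dot U=\lambda W-\Delta\dot w-2\nabla w\cdot\nabla\dot w .
\]
Then $H=D^*D+U$. Let $H\psi=\mu\psi$ with $\psi$ real, and let $\phi=e^{-w}\psi$. We have $D\psi=e^w\nabla\phi$ and $\dv(e^{2w}\nabla\phi)=(U-\mu)e^{2w}\phi$. We also have $\lambda W-\dot U=e^{-2w}\dv(e^{2w}\nabla\dot w)$. Two integrations by parts give
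\begin{equation}\label{FH}
\int(\lambda W-\dot U)\psi^2=\int\dot w\,\dv\big(e^{2w}\nabla(\phi^2)\big)=2\int\dot w\big(|D\psi|^2+(U-\mu)\psi^2\big).
\end{equation}

We look for small $w$ and $\dot w$ such that $U$ and $\dot U$ are both almost equal to $E_\lambda$. With $K=(k^2-\Delta)^{-1}$ define
\[
F_1=-V,\qquad w_j=K(F_j-\E F_j),\qquad F_j=\sum_{i=1}^{j-1}\nabla w_i\cdot\nabla w_{j-i}\quad(j\geq2).
\]
Let $w=\sum_{j=1}^m\lambda^jw_j$, where $m=1$ if $d\leq2$ and $m=\lceil16/\eps\rceil$ if $d\geq3$. Then
\begin{equation}\label{U}
U=-k^2w-\sum_{j=2}^m\lambda^j\,\E F_j-\sum_{i,j\leq m,\ i+j>m}\lambda^{i+j}\,\nabla w_i\cdot\nabla w_j .
\end{equation}
To define $\dot w$, repeat the construction with $u+s\tilde u$ in place of $u$ and differentiate $w$ at $s=0$. Then $\dot U$ is the derivative of \eqref{U} at $s=0$.

\begin{remark}
Exponential transformations of this type were used in \cite{HL,MZ} to construct models with white noise potentials. The proof of the next lemma is an instance of the Weinberg--Hepp power counting, see \cite{R}.
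\end{remark}

Let $\tau$ be a rooted binary tree, each leaf of which carries a function $v$ satisfying \eqref{u}. We put $F_\tau=-v*\xi_L$ if $\tau$ is a single leaf, and $F_\tau=\nabla KF_{\tau_1}\cdot\nabla KF_{\tau_2}$ if $\tau$ has the branches $\tau_1$ and $\tau_2$. The operator $\nabla K$ annihilates constants, so $F_j$ is a finite sum of fields $F_\tau$ with $j$ leaves. By the Leibniz rule the same is true of its derivatives in $x$ and in $s$.

\begin{lemma}\label{trees}
Let $d\geq3$, and let each of $T,T'$ be one of the operators $kK,\partial_1K,\dots,\partial_dK$. If $\tau$ and $\tau'$ together have $2b$ leaves, then
\[
\big|\Cov\big(TF_\tau(0),T'F_{\tau'}(0)\big)\big|\leq C\Lambda^Ck^{-(b-2)_+},
\]
where $C$ depends on the trees and on the functions at their leaves. If the number of leaves is odd, the covariance is zero.
\end{lemma}

\begin{proof}
Since $L\geq1/k$, the kernels of $T$, $T'$, and $\nabla K$ are bounded by $C|x|^{1-d}e^{-ck|x|}$. Join the tops of the two trees to a new vertex, the root, placed at the origin. By Wick's theorem \cite{J} the covariance is a sum over pairings of the leaves. Each term is an integral over the positions of the other vertices. Every edge contributes one of the above kernels, and every pair contributes a covariance bounded by $Ce^{-c_0|x|/2}$.

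Suppose that the leaves below some vertex other than the root are paired among themselves. If this vertex is the top of $\tau$ or $\tau'$, the pairing does not occur in the covariance. Otherwise, integrating over the vertices below it gives a constant, and this constant is annihilated by $\nabla K$. We discard all such pairings.

In the remaining terms we take absolute values, fix the unit cube of every vertex, and integrate within these cubes, starting from the leaves. This replaces each integral by a sum over the centers of the unit cubes, and each kernel by $CG(x)$, where
\[
G(x)=(1+|x|)^{1-d}e^{-ck|x|}.
\]
We may assume $c<c_0/2$. Then $\sum_yG(x-y)e^{-c_0|y|/2}\leq CG(x)$, so the two leaves of each pair may be merged into one vertex. We arrive at a connected graph consisting of the root, the branch vertices, which have degree three, and $b$ merged vertices. Because of the pairings that were discarded, every edge lies on a cycle. We have to estimate the sum of $\prod_{\text{edges}}G$ over the positions of the vertices.

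Split the vertices into $n\geq2$ connected blocks, and let $e$ be the number of edges between different blocks. At least two edges leave each block. A block consisting only of branch vertices is a tree, so at least three edges leave it. Apart from the block of the root, at most $b$ blocks are not of this kind. Hence $2e\geq3(n-1)-b+2$. Since also $e\geq n-1$,
\begin{equation}\label{count}
d(n-1)-(d-1)e=3(n-1)-2e-(d-3)(e-n+1)\leq(b-2)_+ .
\end{equation}
For $n=1$ and $e=0$ this inequality holds as well.

Define the scale of an edge as the least integer $i\geq0$ such that its length is at most $2^i$. Fix the scales of all edges, and let $S$ be the largest of them. The edges of scale at most $i$ split the vertices into $n_i$ connected blocks, with $e_i$ edges between different blocks. The product of the factors $G$ is at most
\[
Ce^{-ck2^{S-1}}\prod_{0\leq i<S}2^{-(d-1)e_i}.
\]
A spanning tree chosen greedily in the order of increasing scale has $n_i-1$ edges of scale larger than $i$. So the number of configurations with the given scales is at most $C\prod_{0\leq i<S}2^{d(n_i-1)}$. For a given $S$ there are at most $(S+1)^C$ choices of scales. By \eqref{count} the whole sum is at most
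\[
C\sum_{S\geq0}(S+1)^C\,2^{S(b-2)_+}e^{-ck2^{S-1}}\leq C\Lambda^{C+1}k^{-(b-2)_+}.\qedhere
\]
\end{proof}

The field
\[
X=\big(w,\ \dot w,\ k^{-2}(U-E_\lambda),\ k^{-2}(\dot U-E_\lambda)\big)
\]
is polynomial of degree $2m$. Let $M(y)=\sup_{|x-y|\leq r}|X(x)|$ with $r=2\sqrt d/k$.

\begin{lemma}\label{corrector}
For every $q<\infty$ we have $\|M(0)\|_q\leq C_q\,\rho^{1-\eps/2}$.
\end{lemma}

\begin{proof}
It is enough to show that for all $\alpha$ and $q$
\begin{equation}\label{point}
\|\partial^\alpha X(0)\|_q\leq C_{\alpha,q}\,\Lambda^C\rho .
\end{equation}
Indeed, the Sobolev inequality on each of the $O(r^d)$ unit cubes involved then gives $\|M(0)\|_q\leq Cr^{d/q}\Lambda^C\rho$. By \eqref{poly} this proves the lemma for large $q$, and hence for all $q$. Recall also that all $L^q$ norms with $q<\infty$ are equivalent on Gaussian polynomials of bounded degree \cite{J}.

As $L\to\infty$,
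\[
\|w_1(0)\|_2^2\to\int\frac{|\hat u(p)|^2}{(|p|^2+k^2)^2}\,\frac{dp}{(2\pi)^d},\qquad
\|\nabla w_1(0)\|_2^2\to\int\frac{|p|^2|\hat u(p)|^2}{(|p|^2+k^2)^2}\,\frac{dp}{(2\pi)^d}.
\]
Let $d\leq2$. The two integrals are $O(k^{d-4})$ and $O(k^{d-2}\Lambda)$, and they remain so if $u$ is replaced by $\partial^\alpha u$ or $\partial^\alpha\tilde u$. Since $U=-k^2w-|\nabla w|^2$ and $\rho^2=\lambda^2k^{d-4}$, we obtain \eqref{point}.

Let $d\geq3$, so that $\rho=\lambda k^{-1/2}$. Now the first integral is $O(k^{-1})$. Together with Lemma \ref{trees} this gives
\[
\|w_j(0)\|_q+\|\nabla w_j(0)\|_q\leq C\Lambda^Ck^{-j/2}\quad(j\geq1),\qquad |\E F_j|\leq C\Lambda^Ck^{2-j/2}\quad(j\geq3).
\]
The same bounds hold for the derivatives in $x$ and $s$. In \eqref{U}, the term $k^2w$ and the terms $\lambda^j\E F_j$ with $j\geq3$ are thus $O(\Lambda^C\rho k^2)$. The last sum is $O(\Lambda^C\rho^{m+1})$, and $\rho^m\leq k^2$ by \eqref{poly}.

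There remains the term $\lambda^2\E F_2$, where $\E F_2=\|\nabla w_1(0)\|_2^2$. From
\[
0\leq\frac1{|p|^2}-\frac{|p|^2}{(|p|^2+k^2)^2}\leq\frac{2k^2}{|p|^2(|p|^2+k^2)}
\]
we get $\E F_2=\sigma+O(k)$ for large $L$. In its derivative with respect to $s$, the function $|\hat u|^2$ is replaced by
\[
2\operatorname{Re}\big(\overline{\hat u}\,\hat{\tilde u}\big)=2|\hat u|^2-\tfrac12\dv\big(p\,|\hat u|^2\big).
\]
Integration by parts shows that $\int|p|^{-2}\dv(p|\hat u|^2)=2\int|p|^{-2}|\hat u|^2$. Therefore $\partial_s\E F_2=\sigma+O(k)$ at $s=0$, with the same constant $\sigma$. Since $\lambda^2k=\rho^2k^2$, this proves \eqref{point}.
\end{proof}

Fix an exponent $q\geq2$, and put
\[
\cR(\psi)=\int(M/\eta)^q\psi^2 .
\]
This quantity dominates the part of $\psi$ lying in the rare regions where $X$ is not small. By Lemmas \ref{wegner} (ii) and \ref{corrector}, for $I\subset(-\infty,4]$ we have $L^{-d}\E\tr[(M/\eta)^qP_I]\leq C\lambda^{-1}\rho^{q\eps/2}|I|$. In view of \eqref{poly}, for any given $l$ we can choose $q$ so that
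\begin{equation}\label{rare}
L^{-d}\,\E\sum_\psi\cR(\psi)\leq C_l\,\rho^l|I|,
\end{equation}
where $\psi$ runs through a real orthonormal eigenbasis of $H$ in the range of $P_I$.

\begin{lemma}\label{eigen}
Let $H\psi=\mu\psi$, where $\psi$ is real and $\|\psi\|=1$, and write $\cR=\cR(\psi)$.

(i) If $0\leq\mu-E_\lambda\leq4k^2$, then $|\langle\psi,\lambda W\psi\rangle-E_\lambda|\leq C(\eta k^2+\cR)$.

(ii) If $\mu\leq E_\lambda+k^2$, then $1\leq4\sum_B\langle e_B,\psi\rangle^2+3\cR$. Here $B$ runs through a partition of $\T_L$ into equal cubes with side $\ell\in[\frac1{12k},\frac1{6k}]$.

(iii) If $\mu\leq E_\lambda-k^2$, then $1\leq2\cR$.
\end{lemma}

\begin{proof}
Call a point \emph{bad} if $|X|>\eta$ there. Treating the bad points separately, we find
\begin{equation}\label{X}
\int|X|^j\psi^2\leq\eta+\cR,\qquad j=1,2.
\end{equation}
Consequently
\begin{equation}\label{kin}
0\leq\|D\psi\|^2=\int(\mu-U)\psi^2\leq\mu-E_\lambda+k^2(\eta+\cR).
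\end{equation}
This proves (iii).

For (i), let $Q$ be a unit cube containing a bad point, and let $Q^*$ be the concentric cube with twice the side. At every point of $Q^*$ we have $M\geq\sup_{Q^*}|X|>\eta$. Test the equation $D^*D\psi=(\mu-U)\psi$ with $\varphi^2\psi$, where $\varphi$ is a cut-off function equal to one on $Q$ and supported in $Q^*$. This gives
\[
\int\varphi^2|D\psi|^2\leq\int\big(4|\nabla\varphi|^2+2\varphi^2(\mu-U)\big)\psi^2 .
\]
Since $\mu-U\leq4+|X|$, it follows that
\[
\int_Q|X||D\psi|^2\leq C\int_{Q^*}M(1+M)\psi^2\leq C\int_{Q^*}(M/\eta)^q\psi^2 .
\]
On all other unit cubes $|X|\leq\eta$. By \eqref{kin} we conclude that
\begin{equation}\label{XD}
\int|X||D\psi|^2\leq\eta\|D\psi\|^2+C\cR\leq C(\eta k^2+\cR).
\end{equation}
The identity \eqref{FH} implies
\[
|\langle\psi,\lambda W\psi\rangle-E_\lambda|\leq k^2\int|X|\psi^2+2\int|X||D\psi|^2+2k^2\int|X|(4+|X|)\psi^2,
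\]
and (i) follows from \eqref{X} and \eqref{XD}.

For (ii), let $B$ be a cube of the partition without bad points. On $B$ we have $|w|\leq\frac14$. Apply the Poincar\'e inequality to $\phi=e^{-w}\psi$, and use $|\psi-\phi|\leq(e^{1/4}-1)|\psi|$. We see that the squared distance in $L^2(B)$ from $\psi$ to the constants is at most $\frac12\int_B\psi^2+4\ell^2\int_B|D\psi|^2$. Hence
\[
\int_B\psi^2\leq2\langle e_B,\psi\rangle^2+8\ell^2\int_B|D\psi|^2 .
\]
If $B$ contains a bad point, then $M>\eta$ on all of $B$. Summing over the partition and using \eqref{kin}, we get
\[
1\leq2\sum_B\langle e_B,\psi\rangle^2+\tfrac29(2+\cR)+\cR,
\]
which implies (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
For (ii) and (iii) take $k^2=\delta$, so that $\rho=\lambda^{\eps/\kappa}$. We sum the inequalities of Lemma \ref{eigen} over the eigenvalues in $I$ and take expectations.

If $I\subset(-\infty,E_\lambda-\delta]$, then Lemma \ref{eigen} (iii) and \eqref{rare} give $N^L(I)\leq C_l\rho^l|I|$. If $I\subset(-\infty,E_\lambda+\delta]$, then Lemma \ref{eigen} (ii), Lemma \ref{wegner} (i), and \eqref{rare} give
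\[
N^L(I)\leq\big(C\lambda^{-1}k^{d/2}+C_l\rho^l\big)|I| .
\]
Since $l$ is arbitrary, parts (iii) and (ii) follow as $L\to\infty$.

For (i) let $k\in[\delta^{1/2},1]$ be arbitrary. By \eqref{poly} we can choose $l$, depending only on $d$ and $\eps$, such that $\rho^l\leq\eta k^d$. Lemma \ref{eigen} (i) and \eqref{rare} then show that \eqref{hyp} holds with
\[
J=(E_\lambda+k^2,E_\lambda+4k^2),\qquad a=E_\lambda,\qquad\alpha=C\eta k^2,\qquad\beta=C\eta k^d .
\]
By Lemma \ref{virial}, the inequality \eqref{ode} holds for $\delta<z<4$, with $a=E_\lambda$ and
\[
\zeta(z)=C\big(\lambda z^{-1/\kappa}\big)^{1-\eps}.
\]
For small $\lambda$ we have $\zeta\leq\frac12$ on this interval, and $z_1=1-E_\lambda<4$. By \eqref{N1},
\[
y(z_1)=z_1^{-d/2}N_\lambda(1)=c_d+O(\zeta(z_1)).
\]
Part (i) is now the second statement in \eqref{odesol}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
For $E\geq1$ we use Theorem \ref{Th1}. Let $E_\lambda+\delta\leq E\leq1$ and $z=E-E_\lambda$. Theorem \ref{Th2} (i) gives
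\[
|n_\lambda(E)-n_0(z)|\leq C\lambda^{1-\eps}z^{d/2-1-(1-\eps)/4}\leq C\lambda^{1-\eps}.
\]
For $d\geq3$ the function $n_0$ is locally H\"older continuous with exponent $\frac12$, so $|n_0(z)-n_0(E)|\leq C\lambda$. Finally, if $E\leq E_\lambda+\delta$, then $n_0(E)\leq C\delta^{1/2}\leq C\lambda$, and Theorem \ref{Th2} (ii) gives $n_\lambda(E)\leq C\lambda^{-1}\delta^{3/4}\leq C\lambda$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} M. Sh. Birman and M. Z. Solomyak, \emph{Remarks on the spectral shift function}, J. Soviet Math. \textbf{3} (1975), 408--419.

\bibitem{BDH} A. Black, R. Drogin, and F. Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, preprint (2025).

\bibitem{CK} M. Campanino and A. Klein, \emph{Anomalies in the one-dimensional Anderson model at weak disorder}, Comm. Math. Phys. \textbf{130} (1990), 441--456.

\bibitem{CH} J.-M. Combes and P. D. Hislop, \emph{Localization for some continuous, random Hamiltonians in $d$-dimensions}, J. Funct. Anal. \textbf{124} (1994), 149--180.

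\bibitem{E} A. Elgart, \emph{Lifshitz tails and localization in the three-dimensional Anderson model}, Duke Math. J. \textbf{146} (2009), 331--360.

\bibitem{FHLM} W. Fischer, T. Hupfer, H. Leschke, and P. M\"uller, \emph{Existence of the density of states for multi-dimensional continuum Schr\"odinger operators with Gaussian random potentials}, Comm. Math. Phys. \textbf{190} (1997), 133--141.

\bibitem{HL} M. Hairer and C. Labb\'e, \emph{A simple construction of the continuum parabolic Anderson model on $\R^2$}, Electron. Commun. Probab. \textbf{20} (2015), no. 43.

\bibitem{HKS} P. D. Hislop, F. Klopp, and J. H. Schenker, \emph{Continuity with respect to disorder of the integrated density of states}, Illinois J. Math. \textbf{49} (2005), 893--904.

\bibitem{HLMW} T. Hupfer, H. Leschke, P. M\"uller, and S. Warzel, \emph{The absolute continuity of the integrated density of states for magnetic Schr\"odinger operators with certain unbounded random potentials}, Comm. Math. Phys. \textbf{221} (2001), 229--254.

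\bibitem{J} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem{MZ} T. Matsuda and W. van Zuijlen, \emph{Anderson Hamiltonians with singular potentials}, preprint (2022).

\bibitem{PF} L. Pastur and A. Figotin, \emph{Spectra of Random and Almost-Periodic Operators}, Springer, 1992.

\bibitem{P} G. Poirot, \emph{Mean Green's function of the Anderson model at weak disorder with an infra-red cut-off}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{70} (1999), 101--146.

\bibitem{R} V. Rivasseau, \emph{From Perturbative to Constructive Renormalization}, Princeton University Press, 1991.

\bibitem{S} J. H. Schenker, \emph{H\"older equicontinuity of the integrated density of states at weak disorder}, Lett. Math. Phys. \textbf{70} (2004), 195--209.

\bibitem{St} P. Stollmann, \emph{From uncertainty principles to Wegner estimates}, Math. Phys. Anal. Geom. \textbf{13} (2010), 145--157.

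\bibitem{W} F. Wegner, \emph{Bounds on the density of states in disordered systems}, Z. Phys. B \textbf{44} (1981), 9--15.

\end{thebibliography}

\end{document}
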